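\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\DT}{\mathcal{DT}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\fHP}{\overline{\mathrm{HP}}}
\newcommand{\RH}{\widehat{\mathrm{RH}}{}^{-1}}
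\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\DeclareMathOperator{\QCoh}{\mathsf{QCoh}}
\DeclareMathOperator{\IndCoh}{\mathsf{IndCoh}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\MF}{\mathsf{MF}}
\DeclareMathOperator{\Sg}{\mathsf{Sg}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Ch}{Ch}

\title{Toda's conjecture on the periodic cyclic homology of DT categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Toda attaches a dg-category $\DT(U)$ to a conic open substack $U$ of the
$(-1)$-shifted cotangent bundle of a quasi-smooth stack $M$. When $U$ is a scheme,
he conjectures that the periodic cyclic homology of $\DT(U)$ is the cohomological
Donaldson--Thomas invariant of $U$. We prove this whenever $M$ is the quotient of a
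quasi-projective derived scheme by a linearized action of a reductive group.
This settles the conjecture for stable sheaves, stable pairs and ideal sheaves on
every local surface. When $U$ has stabilizers, we identify the fiber of periodic
cyclic homology at each equivariant parameter with the cohomological invariant of
a fixed locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of main result}
For a function $w$ on a smooth quasi-projective complex variety, Efimov's theorem
\cite{Efi18} identifies the periodic cyclic homology of the category of matrix
factorizations of $w$ with the cohomology of the vanishing cycles of $w$.
Moduli spaces of sheaves on Calabi--Yau threefolds are critical loci only locally.
Given an orientation, the local vanishing cycles glue to a perverse sheaf
\cite{BBDJS15,BBBJ15}, whose cohomology is the \emph{cohomological
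Donaldson--Thomas (DT) invariant} of the moduli space.

Toda \cite{Tod24} globalizes the other side of Efimov's theorem for local surfaces,
i.e.\ total spaces of canonical bundles of smooth projective surfaces. There the
moduli space is a conic open substack $U$ of
\[\Sing(M):=(T^*[-1]M)^{\cl}\]
for a quasi-smooth derived stack $M$. If $Z$ is the complement of $U$, the
\emph{DT category} of $U$ is the quotient
\[\DT(U):=\Coh(M)/\Coh_Z(M)\]
by the complexes with singular support in $Z$. The stack $\Sing(M)$ is canonically
oriented, so it also carries a DT perverse sheaf $\varphi_M$. For $U$ a scheme, Toda
conjectures that the two globalizations match \cite[Conjecture 3.3.4]{Tod24}.

The conjecture concerns the periodic cyclic homology $\fHP_\bullet$ of the underlying
$\Z/2$-graded category, which is a bundle with connection over $\C(\!(u)\!)$.
We write $\RH(V,\tau)$ for the regular singular connection on $V(\!(u)\!)$ with
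monodromy $\tau$, and $\HP_\bullet$ for the ordinary $\C$-linear theory.
Call a stack \emph{basic} if it is the quotient of a quasi-affine derived scheme by
a reductive group.

\begin{thm}[``Toda's conjecture'' (Theorem \ref{thm:main})]\label{thm:intro}
Let $M$ be a basic quasi-smooth stack, and let $U\subset\Sing(M)$ be a conic open
substack which is an algebraic space. There is an isomorphism of $\Z/2$-graded
bundles with connection
\[\fHP_\bullet(\DT(U))\simeq
\RH\big(H^{\bullet+\vdim M}(U,\varphi_M),\,(-1)^\bullet\big).\]
Moreover, $\HP_i(\DT(U))\simeq\bigoplus_{j\equiv i\ (2)}H^{j+\vdim M}(U,\varphi_M)$
as complex vector spaces.
\end{thm}

\begin{rem}
The quotient of a quasi-projective derived scheme by a linearized reductive group
action is basic, with no condition on the stabilizers; for classical stacks with affine stabilizers, being
basic is a form of the resolution property (cf.\ \cite{Tot04}). In particular,
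Theorem \ref{thm:intro} applies to Toda's DT categories of stable sheaves and to his
PT and MNOP categories, for every surface and every numerical class
(Corollary \ref{cor:surfaces}).

Toda formulates the conjecture for all quasi-smooth QCA stacks, and we do not treat
those which are not basic. We also do not claim that the isomorphism is canonical,
since the last step of the proof cancels a multiplicity.
\end{rem}

Our second result allows $U$ to have arbitrary stabilizers. Write $M=X/G$ with
$G=\mathrm{GL}_n$ and $X$ quasi-affine, and let $\widetilde U\subset\Sing(X)$ be the
preimage of $U$. The complex $\HP(\DT(U))$ is a module over $A=\cO(G/\!\!/G)$.
For semisimple $\alpha\in G$, the fixed locus $\widetilde U^\alpha$ is a conic open
subscheme of $\Sing(X^\alpha)$, where $X^\alpha$ is the derived fixed locus.

\begin{thm}[Theorem \ref{thm:fibers}]\label{thm:intro2}
For every conic open $U\subset\Sing(M)$ and every semisimple $\alpha\in G$,
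\[H_i\big(\HP(\DT(U))\otimes_A\C_\alpha\big)\simeq
\bigoplus_{j\equiv i\ (2)}H^{j+\vdim X^\alpha}
\big(\widetilde U^\alpha,\varphi_{X^\alpha}\big).\]
\end{thm}

\subsection{Motivation}

\subsubsection{What was known}
The conjecture is the precise sense in which $\DT(U)$ categorifies DT theory.
Toda proves its Euler characteristic version under a restrictive hypothesis on $M$,
which holds for example when $M^{\cl}$ is a quasi-projective scheme
\cite[\S1.2]{Tod24}. Schefers \cite[Main Theorem 2]{Sch23} identifies the
periodized cyclic homology with $\varphi_M$, as sheaves in the conic Zariski
topology, when $M$ is a derived \emph{scheme} presented as the zero fiber of a map from a
smooth scheme to a vector space. For quivers with potential, where the critical locus
is global from the start, related comparisons are due to P\u{a}durariu--Toda
\cite{PT23}.

Moduli problems on local surfaces are generally of neither type. A stable sheaf on the
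threefold can push forward to an unstable sheaf on the surface. Thus $M$ may have
non-reductive stabilizers even though $U$ is a scheme, and it comes with no global
equations.

\subsubsection{Tate fixed points and affine bundles}
Global equations do exist on a suitable affine bundle over $M$. Passing to an affine
bundle does not change cohomology, so the problem is to show that periodic cyclic
homology is just as insensitive. Over a scheme one can trivialize the bundle locally.
Over a stack with unipotent stabilizers this is impossible, as
$\mathrm{pt}\to B\mathbb{G}_a$ shows. We argue instead with $S^1$-equivariant sheaves
on the full loop space, localized at an equivariant parameter.

Localization over $G/\!\!/G$, and the shift from a parameter $\alpha$ to the identity,
were developed for loop spaces by Chen \cite{Che20}. Erlikhman--Schefers \cite{ES26}
use these techniques to prove nil-invariance of Tate fixed points on the full loop
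space; see \cite[\S1.2.3]{ES26} for the fact, used repeatedly below, that the Tate
construction kills induced objects.

\subsubsection{Extended example}
\begin{exmp}
Let $M=\Spec\Sym(\C^n[1])/\Gm$, with the scaling action. Then $\vdim M=-n-1$ and
$\Sing(M)=\C^n/\Gm$. The even periodic cyclic homology of $\Coh(M)$ is
$A=\C[t^{\pm1}]$, and the odd part vanishes. Each fiber is one-dimensional, in
agreement with Theorem \ref{thm:intro2}, since each fixed locus in $\C^n$ is
contractible.

Now take $U=\mathbb{P}^{n-1}$. Koszul duality gives
$\DT(U)\simeq\Coh(\mathbb{P}^{n-1})$, so the even part becomes
$\C[t^{\pm1}]/(t-1)^n$. This has the dimension of the cohomology of
$\varphi_M|_U=\C[n-1]$, as Theorem \ref{thm:intro} predicts. Its derived fiber is zero
at $\alpha\ne1$, and is $H^\bullet(\C^n\smallsetminus0)$ at $\alpha=1$.
\end{exmp}

\subsection{Outline of proof}

\subsubsection{Base change}
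We first realize any closed cone $Z\subset\Sing(M)$ by a proper map to $M$ from a
quasi-smooth stack (Lemma \ref{lem:realize}). This produces enough coherent complexes
with singular support in $Z$, and shows that DT categories commute with smooth base
change.

\subsubsection{Homotopy invariance}
The universal torsor under a line bundle lives over $B\Aff$, where $\Aff$ is the group
of maps $x\mapsto ax+b$. Its effect on Hochschild homology, with any coefficient
category, is governed by a single $S^1$-equivariant sheaf on $\Aff/\Aff$. We compute
this sheaf and find that it is induced (Lemma \ref{lem:key}). Invariance under all
affine bundles follows (Theorem \ref{thm:homotopy}).

\subsubsection{Reduction to Efimov's theorem}
A flag bundle followed by affine bundles replaces $M$ with the zero locus of an
equivariant section, modulo a torus. (This passage to a torus is standard in
equivariant $K$-theory; cf.\ \cite{HLP20}.) Koszul duality turns $\DT(U)$ into a
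category of graded matrix factorizations. The torus acts freely near the critical
locus, and after one more affine bundle the quotient is an affine variety, to which
Efimov's theorem applies.

\subsection{Structure of paper}
Section \ref{sec:conv} fixes notation, and Section \ref{sec:prelim} gathers
preparatory lemmas and results quoted from the literature. Sections \ref{sec:DT} and
\ref{sec:homotopy} prove base change and homotopy invariance, and are independent of
each other. Section \ref{sec:kuranishi} treats zero loci modulo a torus.
Section \ref{sec:basic} deduces the two main theorems.

\section{Conventions and notation}\label{sec:conv}

\subsubsection{Stacks}
We work over $\C$. Stacks are derived Artin $1$-stacks, almost of finite type and with
bounded structure sheaf. We write $X/G$ for a quotient stack, $\LL_M$ for the cotangent
complex, and $\cL M$ for the loop stack. An \emph{affine bundle} is a torsor under a
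vector bundle, and an \emph{iterated affine bundle} is a finite composite of these.
The fixed locus of a semisimple element $\alpha$ is the derived fixed locus of the
Zariski closure of $\langle\alpha\rangle$. Its cotangent complex is the invariant part
of $\LL_X|_{X^\alpha}$, so $\Sing(X^\alpha)=\Sing(X)^\alpha$ for quasi-smooth $X$.

\subsubsection{Categories}
All functors are derived. Small dg-categories, including quotients and tensor
products, are idempotent-completed; this does not change Hochschild homology.
For a $\Perf(M)$-linear category $\sC$ and a map $M'\to M$, we put
$\sC_{M'}:=\sC\otimes_{\Perf(M)}\Perf(M')$.

\subsubsection{Tate invariants}
We identify mixed complexes $(C,b,B)$ with complexes with $S^1$-action, and set
$\HP(\sC)=\HH(\sC)^{tS^1}$. Let $\overline C$ be the $\Z/2$-graded complex obtained
from $C$ by direct sums, and let $C^{\mathrm{per}}$ be the homology of
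$(\overline C(\!(u)\!),b+uB)$. Then $\fHP_\bullet(\sC)=\HH(\sC)^{\mathrm{per}}$.
Its connection is compatible with dg-functors \cite[\S3.3]{Efi18}.

A mixed complex is \emph{negligible} if it lies in the thick subcategory generated by
the induced complexes $\C[S^1]\otimes V$, where $V$ is any complex. Both $C^{tS^1}$ and
$C^{\mathrm{per}}$ vanish for such $C$. A map of mixed complexes is a
\emph{periodic equivalence} if its cone is negligible, and we use the same term for a
functor which induces one on $\HH$.

\subsubsection{Vanishing cycles}
Constructible sheaves have complex coefficients, and $\phi_w$ is the vanishing cycles
functor, shifted so as to be perverse exact. It is convenient to put
$\Phi_M:=\varphi_M[-\vdim M]$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mixed complexes}
The following lemma is needed only for the assertions about $\HP$.

\begin{lem}\label{lem:fold}
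If $C^{\mathrm{per}}$ is finite-dimensional over $\C(\!(u)\!)$, then
$\dim_\C H_i(C^{tS^1})=\dim_{\C(\!(u)\!)}C^{\mathrm{per}}_i$ for all $i$.
\end{lem}

\begin{proof}
Let $N$ be the homology of $C^{S^1}$. It is a graded $\C[u]$-module, derived
$u$-complete in the graded sense, and $C^{S^1}\simeq N$ because $\C[u]$ is hereditary.
Write $(-)^\wedge$ for derived $u$-completion after reducing the grading modulo $2$.
Then $\overline C[\![u]\!]\simeq N^\wedge$, so we must compare $N[u^{-1}]$ with
$N^\wedge[u^{-1}]$.

If $x_k=ux_{k+1}$ for all $k\geq0$ in $N$, the homogeneous components of the $x_k$ form
sequences of the same kind, which vanish by completeness. So $N$ has no nonzero
divisible submodule. Let $N'$ be its torsion submodule and $N''=N/N'$. The three derived
completions are then ordinary modules, and
$0\to N'^\wedge\to N^\wedge\to N''^\wedge\to0$ is exact.

We claim that $N'$ is killed by a power of $u$. By Kulikov's theorem on basic
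submodules (\cite[\S\S27, 32, 33]{Fuc70}, valid over any discrete valuation ring), $N'$
has a pure submodule $N_0=\bigoplus_j\C[u]/(u^{n_j})\,e_j$ with divisible quotient.
If the $n_j$ are bounded, then $N_0$ is a summand, and so $N'=N_0$. Suppose they are
unbounded. The module $N'^\wedge$ surjects onto the $u$-adic completion of $N_0$. Choose
infinitely many disjoint sequences of distinct indices $(j_k)_k$ with $n_{j_k}\ge2k$.
The corresponding elements $\sum_ku^ke_{j_k}$ are linearly independent over
$\C[\![u]\!]$, contrary to hypothesis.

Thus $N''$ is graded complete, and $C^{\mathrm{per}}=N''^\wedge[u^{-1}]$. As $N''$ is
torsion-free, $N''^\wedge$ is topologically free on a basis of $N''/u$. So this basis is
finite, and by Nakayama's lemma a homogeneous lift of it is a basis of $N''$.
\end{proof}

\subsection{Stacks}

\begin{defn}
A stack is \emph{basic} if it has the form $X/G$, where $G$ is reductive and $X$ is a
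derived scheme such that $X^{\cl}$ is quasi-affine.
\end{defn}

One may always take $G=\mathrm{GL}_n$, since $\mathrm{GL}_n/G$ is affine for any
embedding $G\subset\mathrm{GL}_n$. If $X$ merely has a $G$-equivariant line bundle which
is ample on $X^{\cl}$, then $X/G$ is basic: it is the quotient of the associated
$\Gm$-torsor by $G\times\Gm$. In particular, affine bundles and flag bundles over basic
stacks are basic.

We need the equivariant form of Jouanolou's trick (cf.\ \cite{Hoy17}).

\begin{lem}\label{lem:jouanolou}
Let $M=X/G$ be basic. There is an affine bundle $q:X'/G\to M$ with $X'$ affine.
Moreover, $q_*\cO=\operatorname{colim}_m\mathcal{V}_m$ for a sequence of vector bundles
$\mathcal{V}_m$ with compatible nowhere vanishing sections $\cO\to\mathcal{V}_m$ inducing the unit.
\end{lem}

\begin{proof}
Cover $X^{\cl}$ by finitely many affine principal opens $X^{\cl}_f$. A power of each $f$
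lifts to $H^0(X,\cO)$. Indeed, the spectral sequence
$H^p(X^{\cl},\mathcal{H}^r\cO_X)\Rightarrow H^{p+r}(X,\cO)$ has finitely many nonzero
differentials, these are derivations, and $f$ acts locally nilpotently on the terms
with $p>0$.

Let $V$ be the representation spanned by the $G$-translates of these lifts. As $G$ is
reductive, we get an equivariant map $\sigma:X\to V^\vee\smallsetminus0$. It is affine,
because each translate has affine nonvanishing locus. Let $X'$ be the pullback along
$\sigma$ of the affine variety
$\{(\lambda,v)\in V^\vee\times V:\langle\lambda,v\rangle=1\}$, which is an affine bundle
over $V^\vee\smallsetminus0$. Then $X'$ is affine, and we may take
$\mathcal{V}_m=\Sym^m(V^\vee)\otimes\cO$, with the sections $\sigma^m$.
\end{proof}

The proof shows that $X$ is quasi-affine as a derived scheme. Consequently $M$ is a
perfect stack of finite cohomological dimension, and $\Perf$ takes fiber products of
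such stacks to tensor products \cite{BFN10}.

\begin{defn}
Let $T$ be a torus. A \emph{Kuranishi chart} $(Y,E,s)$ consists of the nonvanishing
locus $Y$ of an invariant function on a representation of $T$, a representation $E$, and
an equivariant map $s:Y\to E$ which is not identically zero on any nonempty fixed locus
$Y^\alpha$, $\alpha\in T$. We write $Z(s)$ for the derived zero locus, and
\[w:Y\times E^\vee\to\C,\qquad w(y,\xi)=\langle\xi,s(y)\rangle.\]
\end{defn}

The group $\Gm$ scales $E^\vee$, the function $w$ has weight one, and
$\Sing(Z(s))=\Crit(w)\subset w^{-1}(0)$.

\begin{lem}\label{lem:chart}
Let $T$ be a torus acting on a quasi-smooth derived scheme $X$ with $X^{\cl}$
quasi-affine. There is a Kuranishi chart with a $T$-equivariant iterated affine bundle
$Z(s)\to X$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:jouanolou} we may assume that $X$ is affine, so that extensions of
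equivariant vector bundles split. Embed $X$ equivariantly in a representation $V$. The
conormal complex $\cN=\LL_{X/V}[-1]$ is a vector bundle, and we can write
$\cN\oplus\cN'\simeq E^\vee\otimes\cO_X$ for a representation $E$.

Let $X_1=\Spec_X\Sym\cN$. This is a vector bundle over $X$, closed in $X\times E$ with
conormal bundle $\cN'$. Its conormal bundle in $V\times E$ is an extension of $\cN'$ by
$\cN$, and so is isomorphic to $E^\vee\otimes\cO$. If $I$ is the fiber of
$\cO(V\times E)\to\cO(X_1)$, then $H^0(I)$ surjects onto $H^0$ of the sections of the conormal
bundle. Lifting $E^\vee$ equivariantly to $I$ gives a map $s:V\times E\to E$ and a closed
immersion $X_1\to Z(s)$. The latter induces an isomorphism on conormal bundles, so it is
\'etale, and hence open.

Choose an invariant function on $V\times E$ which equals $1$ on $X_1^{\cl}$ and $0$ on the
rest of $Z(s)^{\cl}$, and let $Y$ be its nonvanishing locus. Then $X_1=Z(s|_Y)$.
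Finally, replace $(Y,E,s)$ with $(Y\times\C,E\oplus\C,s\times\mathrm{id})$, where $T$
acts trivially on $\C$. This leaves $Z(s)$ unchanged and ensures the nonvanishing
condition.
\end{proof}

\subsection{Singular support}
For $M$ basic and quasi-smooth, $\IndCoh(M)=\Ind(\Coh(M))$ by \cite{DG13}. A closed
conic subset $Z\subset\Sing(M)$ determines full subcategories $\IndCoh_Z(M)$ and
$\Coh_Z(M)$. For the zero section these are $\QCoh(M)$ and $\Perf(M)$. A map
$f:M'\to M$ induces $\Sing(f):\Sing(M)\times_MM'\to\Sing(M')$, given on fibers by
$H^{-1}$ of the codifferential.

\begin{thm}[{Arinkin--Gaitsgory \cite[\S\S7.1, 7.6, 7.8, 8.4]{AG15}}]\label{thm:AG}
Let $f:M'\to M$ be a schematic map of basic quasi-smooth stacks.
\begin{enumerate}
\item Suppose that $f$ is proper, and let $Z$ be the image in $\Sing(M)$ of the kernel
of $\Sing(f)$. Then $f_*$ sends $\QCoh(M')\subset\IndCoh(M')$ into $\IndCoh_Z(M)$, and the
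image generates under colimits.
\item Suppose that $f$ is smooth. Then $\Sing(f)$ is an isomorphism. If $Z'$ is the
preimage of a closed conic subset $Z$, pullback gives
$\IndCoh_Z(M)\otimes_{\QCoh(M)}\QCoh(M')\simeq\IndCoh_{Z'}(M')$.
\end{enumerate}
\end{thm}

\subsection{The DT sheaf}

\begin{thm}[{Efimov \cite[Theorem 1.1]{Efi18}}]\label{thm:efimov}
Let $w$ be a function on a smooth quasi-projective variety $S$. The periodic cyclic
homology of the $\Z/2$-graded category $\MF(S,w)$ is
$\RH\big(H^\bullet(w^{-1}(0),\phi_w\C),(-1)^\bullet\tau\big)$, where $\tau$ is the
monodromy.
\end{thm}

\begin{lem}\label{lem:sheaf}
Let $(Y,E,s)$ be a Kuranishi chart, and let $Z(s)/T\to M$ be a smooth map of quasi-smooth
stacks. The pullback of $\Phi_M$ to $\Crit(w)/T$ is isomorphic to $\phi_w\C[2\dim E]$.
\end{lem}

\begin{proof}
The two complexes are perverse up to the same shift. Since $T$ is connected, it is
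enough to compare them on $\Crit(w)$. The canonical d-critical structure and orientation
are compatible with smooth base change \cite[\S4]{Kin22}, so the pullback of $\Phi_M$ to
$\Crit(w)$ is $\Phi_{Z(s)}$. By \cite[Lemma 2.7]{Kin22}, the pair $(Y\times E^\vee,w)$ is a
critical chart for $\Sing(Z(s))$. The construction of the DT sheaf \cite{BBDJS15} then gives
\[\Phi_{Z(s)}\simeq\phi_w\C[2\dim E]\otimes\Lambda\]
for a local system $\Lambda$ of rank one. Scaling retracts $\Crit(w)$ onto $Z(s)^{\cl}$, so
$\Lambda=\pi^*\Lambda_0$, where $\pi:\Crit(w)\to Z(s)^{\cl}$ is the projection.

The dimensional reduction theorems of Kinjo \cite[Theorem 4.14]{Kin22} and Davison
\cite[Theorem A.1]{Dav17} say, respectively, that $\pi_!\Phi_{Z(s)}\simeq\C$ and
$\pi_!\phi_w\C[2\dim E]\simeq\C$. By the projection formula, $\Lambda_0$ is trivial.
\end{proof}

\section{DT categories}\label{sec:DT}

In this section $M$ is a basic quasi-smooth stack, $Z\subset\Sing(M)$ is closed and
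conic, and $U$ is its complement. The category $\DT(U)=\Coh(M)/\Coh_Z(M)$, written
$\DT^{\C^*}$ in \cite{Tod24}, is $\Perf(M)$-linear.

\subsection{Complexes with prescribed singular support}

\begin{lem}\label{lem:realize}
There is a basic quasi-smooth stack $P'$ with a schematic proper map $f:P'\to M$ such
that the image of the kernel of $\Sing(f)$ is $Z$.
\end{lem}

\begin{proof}
Let $Z_0\subset M^{\cl}$ be the intersection of $Z$ with the zero section, and let
$\mathbb{P}(Z)$ be the projectivization of $Z$, both with their reduced structures.
Equivariant resolution of singularities gives smooth stacks $P_0$ and $P_1$, projective
and surjective over $Z_0$ and $\mathbb{P}(Z)$ respectively. Put $P=P_0\sqcup P_1$. This is a
smooth basic stack, with a map $g:P\to M$.

Let $L$ be the vector bundle on $P$ which is zero on $P_0$ and is the tautological line
on $P_1$. There is a tautological map $L[1]\to g^*\LL_M$. At each point $p$ it embeds
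$L_p$ in $H^{-1}(\LL_M|_{g(p)})$, and these subspaces sweep out $Z$. Its cone
$\mathcal{E}$ therefore has Tor-amplitude in degrees $\ge-1$, so $\mathcal{E}^\vee[1]$ is
connective. On a quasi-affine scheme, $\mathcal{H}^0$ of a complex is generated by the
global sections of the complex. Since the group is reductive, there is a vector bundle
$Q$ and a map $Q^\vee\to\mathcal{E}^\vee[1]$ which is surjective on $\mathcal{H}^0$.
Dualizing gives a map
\[\delta:g^*\LL_M\to\mathcal{E}\to Q[1]\]
with the property
\begin{equation}\tag{$*$}
\ker H^{-1}(\delta_p)=L_p\quad\text{for every point }p\text{ of }P.
\end{equation}
This property persists if we replace $Q$ by a vector bundle containing it as a subbundle.

Set $P(Q)=\Spec_P\Sym(Q[1])$, a basic quasi-smooth stack with truncation $P$. Let
$P_{\le k}(Q)$ be its $k$-th Postnikov truncation. Thus $P_{\le k}(Q)$ is a square-zero
extension of $P_{\le k-1}(Q)$ by $\Lambda^kQ[k]$, functorially in $Q$. The first extension
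is trivial, so $\delta$ extends $g$ to a map $f_1:P_{\le1}(Q)\to M$. We now extend $f_1$
to $P(Q)$, enlarging $Q$ as needed.

Suppose that $f_{k-1}$ has been constructed, with $k\ge2$. The obstruction to extending
it is a class
\[o\in H^{k+1}\big(P,\,g^*\LL_M^\vee\otimes\Lambda^kQ\big).\]
The complex $g^*\LL_M^\vee\otimes\Lambda^kQ$ lives in degrees $\le1$. Hence $o$ vanishes
on the affine bundle over $P$ given by Lemma \ref{lem:jouanolou}. Cohomology on $P$
commutes with filtered colimits, so $o$ is killed by tensoring with one of the nowhere
vanishing sections $\sigma:\cO\to\mathcal{V}=\mathcal{V}_m$. Consider the subbundle inclusion
$\mathrm{id}\otimes\sigma:Q\to Q\otimes\mathcal{V}$. In characteristic zero, its $k$-th
exterior power factors as
\[\Lambda^kQ\xrightarrow{\ \sigma\ }\Lambda^kQ\otimes\mathcal{V}
\xrightarrow{\ \sigma^{k-1}\ }\Lambda^kQ\otimes\Sym^k\mathcal{V}
\longrightarrow\Lambda^k(Q\otimes\mathcal{V}),\]
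and so kills $o$. By naturality of the obstruction, the composite
$P_{\le k-1}(Q\otimes\mathcal{V})\to P_{\le k-1}(Q)\to M$ extends to
$P_{\le k}(Q\otimes\mathcal{V})$. Replace $Q$ with $Q\otimes\mathcal{V}$ and continue.

Once $k$ exceeds the cohomological dimension of $P$, the obstruction groups vanish for
every $Q$, and no further enlargement is needed. Since $P_{\le k}(Q)=P(Q)$ for
$k\ge\operatorname{rank}Q$, we obtain a map $f:P'=P(Q)\to M$. It is schematic and proper
because its truncation is. Finally, $\LL_{P'}|_P=\LL_P\oplus Q[1]$, and the second component of the
codifferential of $f$ is $\delta$. The lemma now follows from $(*)$.
\end{proof}

The next statement is known for global complete intersections \cite{AG15}, and for
stacks with good moduli spaces \cite[\S7.2]{Tod24}.

\begin{prop}\label{prop:compact}
We have $\IndCoh_Z(M)=\Ind(\Coh_Z(M))$.
\end{prop}

\begin{proof}
Take $f$ as in Lemma \ref{lem:realize}. Perfect complexes generate $\QCoh(P')$, and their
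pushforwards are coherent. By Theorem \ref{thm:AG}(1), these pushforwards lie in
$\Coh_Z(M)$ and generate $\IndCoh_Z(M)$.
\end{proof}

\begin{cor}\label{cor:basechange}
Let $M'\to M$ be a smooth schematic map of basic stacks, and let $U'\subset\Sing(M')$ be
the preimage of $U$. Then pullback induces an equivalence $\DT(U)_{M'}\simeq\DT(U')$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:compact} we may pass to compact objects in
Theorem \ref{thm:AG}(2). This gives $\Coh_Z(M)_{M'}\simeq\Coh_{Z'}(M')$, and likewise
$\Coh(M)_{M'}\simeq\Coh(M')$. Base change preserves Verdier quotients.
\end{proof}

\subsection{Koszul duality}
Let $w$ be a nonzero section of a line bundle on a smooth irreducible basic stack
$\mathcal{W}$, with zero locus $\mathcal{W}_0$. Put
\[\Sg(\mathcal{W}):=\Coh(\mathcal{W}_0)/\Perf(\mathcal{W}_0).\]
This is the category of matrix factorizations of $w$ \cite{PV11}, and tensoring with the
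line bundle acts on it as the shift $[2]$. It is also the DT category of the complement
of the zero section in $\Sing(\mathcal{W}_0)$, so Corollary \ref{cor:basechange} applies
to it.

The following is the equivalence of Isik \cite{Isi13}, in the equivariant form with
supports given in \cite[\S2.3]{Tod24}.

\begin{thm}\label{thm:koszul}
Let $(Y,E,s)$ be a Kuranishi chart, and let $W\subset Y\times E^\vee$ be a
$(T\times\Gm)$-stable open subset. Put $U=(W\cap\Crit(w))/T\subset\Sing(Z(s)/T)$. There is
a $\Perf(BT)$-linear equivalence $\DT(U)\simeq\Sg(W/(T\times\Gm))$.
\end{thm}

\section{Homotopy invariance via cyclic sheaves on the loop space}\label{sec:homotopy}

\subsection{The categorified Chern character}

\begin{thm}[{\cite{HSS17}, \cite[Theorem C]{HSSS21}}]\label{thm:chern}
Let $H$ be a linear algebraic group. There is a symmetric monoidal functor $\Ch$ from
$\Perf(BH)$-linear categories to $\QCoh(\cL BH)^{S^1}$, compatible with pushforward along
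maps of classifying stacks. In particular:
\begin{enumerate}
\item $\Gamma(\cL BH,\Ch\sC)\simeq\HH(\sC)$ as mixed complexes;
\item for $p:BH'\to BH$, the functor $\Ch$ sends $p^*:\Perf(BH)\to\Perf(BH')$ to the unit
map $\cO\to(\cL p)_*\cO$.
\end{enumerate}
\end{thm}

Here $\cL BH=H/H$ is the adjoint quotient. Loop rotation gives each sheaf $\cF$ on $H/H$ an
automorphism $\rho$, which at $h\in H$ is the action of $h$ on the fiber (or of $h^{-1}$;
the convention will not matter). The forgetful functor
$\QCoh(H/H)^{S^1}\to\QCoh(H/H)$ has a left adjoint $I$, and the sheaf underlying $I(\cF)$
is the cone of $1-\rho:\cF\to\cF$. We call the objects $I(\cF)$ \emph{induced}.

\begin{lem}\label{lem:induced}
For $\mathcal{K}\in\QCoh(H/H)^{S^1}$ and $\cF\in\QCoh(H/H)$, the mixed complex
$\Gamma(H/H,\mathcal{K}\otimes I(\cF))$ is induced.
\end{lem}

\begin{proof}
The functor $\Gamma(H/H,\mathcal{K}\otimes-)$ is $S^1$-equivariant and preserves colimits,
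so it commutes with induction.
\end{proof}

\subsection{The universal affine line}
The group $\Aff$ acts transitively on $\mathbb{A}^1$ with stabilizer $\Gm$. The map
\[p:B\Gm=\mathbb{A}^1/\Aff\to B\Aff\]
is the universal torsor under a line bundle.

\begin{lem}\label{lem:key}
The cone $\cQ$ of $\cO\to(\cL p)_*\cO$ in $\QCoh(\Aff/\Aff)^{S^1}$ is induced.
\end{lem}

\begin{proof}
Let $R=\cO(\Aff)=\C[a^{\pm1},b]$ and $c=1-a$. The loop stack of $\mathbb{A}^1/\Aff$ is the
quotient by $\Aff$ of the derived locus $\{ax+b=x\}\subset\Aff\times\mathbb{A}^1$. This
locus is classical, with coordinate ring $R'=\C[a^{\pm1},x]$, and $R\to R'$ is the
injection $b\mapsto cx$. So $\cQ=R'/R$ sits in degree zero. It is $c$-power torsion,
with $\C$-basis the monomials $c^ix^j$ for $j>i\ge0$. Filter $\cQ$ by the images of
$\sum_{j\le m}Rx^j$. The $m$-th graded piece, for $m\ge1$, has basis
$c^ix^{i+m}=b^ix^m$ with $i\geq 0$. That is,
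\[\operatorname{gr}_m\cQ=(R/c)\cdot x^m.\]

We now localize at the equivariant parameter $a=1$. Let $R_1$ be obtained from $R$ by
inverting all polynomials in $a$ which do not vanish at $1$. These are conjugation
invariant, so
\[\cF=R_1\otimes_\C(\C[x]/\C)\]
is a sheaf on $\Aff/\Aff$. They also act invertibly on $\cQ$, so the quotient map
$R[x]\to R'$ induces a map $\theta:\cF\to\cQ$. Let $I(\cF)\to\cQ$ be the adjoint
$S^1$-equivariant map. It suffices to show that this is an isomorphism on underlying
sheaves.

Filter $\cF$ by degree in $x$. On $\operatorname{gr}_m\cF=R_1\cdot x^m$, the operator $1-\rho$ is
multiplication by $1-a^{\pm m}$. As $m\ge1$ and the characteristic is zero, this is $c$
times a unit of $R_1$. Hence $1-\rho$ is injective on $\cF$, and its cokernel has an
exhaustive filtration with graded pieces $(R_1/c)\cdot x^m=(R/c)\cdot x^m$. The map
$\operatorname{coker}(1-\rho)\to\cQ$ induced by $\theta$ sends $x^m$ to $x^m$. It is
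therefore an isomorphism on graded pieces, and so an isomorphism.
\end{proof}

\subsection{Homotopy invariance}
If $\mathrm{Fl}\to M$ is the flag bundle of a vector bundle of rank $r$, then
$\Perf(\mathrm{Fl})$ has a full relative exceptional collection of $r!$ line bundles. Thus
\begin{equation}\label{eq:flag}
\HH(\sC_{\mathrm{Fl}})\simeq\HH(\sC)^{\oplus r!},
\end{equation}
naturally in the $\Perf(M)$-linear category $\sC$. The inclusions of the summands are
induced by dg-functors.

\begin{thm}\label{thm:homotopy}
Let $M$ be a basic stack, $M'\to M$ an iterated affine bundle, and $\sC$ any
$\Perf(M)$-linear category. Then $\sC\to\sC_{M'}$ is a periodic equivalence.
\end{thm}

\begin{proof}
Periodic equivalences compose, so we may assume that $M'$ is a torsor under a vector
bundle $V$. Suppose first that $V$ has rank one. Then $M'\to M$ is pulled back from $p$,
and $\sC_{M'}\simeq\sC\otimes_{\Perf(B\Aff)}\Perf(B\Gm)$. By Theorem \ref{thm:chern}, the
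cone of $\HH(\sC)\to\HH(\sC_{M'})$ is $\Gamma(\Aff/\Aff,\Ch\sC\otimes\cQ)$. This is induced,
by Lemmas \ref{lem:induced} and \ref{lem:key}.

In general, let $\mathrm{Fl}$ be the flag bundle of $V$. Over $\mathrm{Fl}$ the torsor
becomes a composite of torsors under line bundles, so the cone of
$\HH(\sC_{\mathrm{Fl}})\to\HH(\sC_{M'\times_M\mathrm{Fl}})$ is negligible. By
\eqref{eq:flag}, the cone we want is a summand of this one.
\end{proof}

The same method computes the fiber at the identity for a torus $T$. Recall that the
Hochschild complex of a $\Perf(BT)$-linear category is a module over
$\HH(\Perf(BT))=\cO(T)$.

\begin{lem}\label{lem:identity}
Let $\sC$ be $\Perf(BT)$-linear, and let $\sC_{\mathrm{pt}}$ be its base change along
$\mathrm{pt}\to BT$. There is a periodic equivalence
$\HH(\sC)\otimes_{\cO(T)}\C_1\to\HH(\sC_{\mathrm{pt}})$.
\end{lem}

\begin{proof}
The category $\QCoh(T/T)$ is a product of copies of $\QCoh(T)$ indexed by the characters
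$\chi$ of $T$, and $\rho$ acts on the factor $\chi$ by the function $\chi^{\pm1}$. By
Theorem \ref{thm:chern}, $\Ch(\Perf(\mathrm{pt}))=\bigoplus_\chi\C_1\otimes\chi$. The summand
with $\chi$ trivial contributes $\HH(\sC)\otimes_{\cO(T)}\C_1$ to $\HH(\sC_{\mathrm{pt}})$.

For nontrivial $\chi$, choose a one-dimensional subtorus $T_\chi$ on which $\chi$ is
nontrivial. Then $1-\chi$ is a uniformizer of the local ring $\cO_{T_\chi,1}$, so the natural map
$I(\cO_{T_\chi,1}\otimes\chi)\to\C_1\otimes\chi$ is an isomorphism. The sum of the remaining
summands is therefore induced, and Lemma \ref{lem:induced} applies.
\end{proof}

\section{The Kuranishi case}\label{sec:kuranishi}

Fix a Kuranishi chart $(Y,E,s)$ for a torus $T$ and a conic open substack
$U=\widetilde U/T$ of $\Crit(w)/T$. Let $W\subset Y\times E^\vee$ be the complement of
$\Crit(w)\smallsetminus\widetilde U$.

\subsection{Free actions}

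\begin{thm}\label{thm:kuranishi}
If $U$ is an algebraic space, then
$\fHP_\bullet(\DT(U))\simeq\RH\big(H^\bullet(U,\phi_w\C),(-1)^\bullet\big)$.
\end{thm}

\begin{proof}
We may assume that $U$ is nonempty. Only finitely many subgroups of $T$ occur as
stabilizers in a representation, so the locus $W^\circ\subset W$ of points with trivial
stabilizer is open.\footnote{This is the reason for passing to a torus. For
$\mathrm{SL}_2$ acting on binary cubics, the analogous locus is not open.}
It is $\Gm$-stable and contains $\widetilde U$. Theorem \ref{thm:koszul} gives
$\DT(U)\simeq\Sg(W^\circ/(T\times\Gm))$.

By Lemma \ref{lem:jouanolou}, there is a $(T\times\Gm)$-equivariant affine bundle
$W'\to W^\circ$ with $W'$ affine. As $T$ acts on $W'$ with trivial stabilizers,
$S=W'/T$ is a smooth affine variety. It inherits a $\Gm$-action and a nonzero function
$w$ of weight one. By Corollary \ref{cor:basechange} and Theorem \ref{thm:homotopy},
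pullback is a periodic equivalence
\[\DT(U)\to\Sg(S/\Gm).\]

Since $S$ is affine, $\Sg(S/\Gm)$ is modelled by matrix factorizations of $w$ on finitely
generated graded projective modules. Reducing the degrees of its Hom complexes modulo
$2$ gives the Hom complexes of the underlying ungraded factorizations. We thus get a
fully faithful functor of $\Z/2$-graded categories to $\MF(S,w)$. On singularity
categories this functor is pullback along $S\to S/\Gm$. Its image thickly generates, by
Corollary \ref{cor:basechange} and because $\cO$ generates $\Perf(w^{-1}(0))$. So it is a Morita
equivalence, and Theorem \ref{thm:efimov} gives
\[\fHP_\bullet(\DT(U))\simeq
\RH\big(H^\bullet(w^{-1}(0),\phi_w\C_S),(-1)^\bullet\tau\big).\]

The complex $\phi_w\C_S$ is supported on $\Crit(w|_S)$, which is an affine bundle over $U$.
Vanishing cycles commute with smooth pullback, so the cohomology on the right is
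$H^\bullet(U,\phi_w\C)$. It remains to see that $\tau=1$. The universal cover $\mathbb{R}$ of
the unit circle in $\Gm$ acts continuously on the pair $(w^{-1}(0),\phi_w\C_S)$. Since $w$ has
weight one, a generator of the deck group acts by the monodromy. A connected group acts
trivially on cohomology, so $\tau=1$.
\end{proof}

\subsection{Arbitrary actions}

\begin{prop}\label{prop:torusfibers}
For any $U$ and any $\alpha\in T$, there is a periodic equivalence
\[\HH(\DT(U))\otimes_{\cO(T)}\C_\alpha\to\HH(\DT(\widetilde U^\alpha)),\]
where $\widetilde U^\alpha$ is regarded as an open subscheme of $\Sing(Z(s)^\alpha)$.
\end{prop}

\begin{proof}
Put $\sC=\Sg(W/(T\times\Gm))\simeq\DT(U)$ and $\sC^\alpha=\Sg(W^\alpha/(T\times\Gm))$, and
abbreviate $\HH(-)\otimes_{\cO(T)}\C_\alpha$ to $\HH(-)_\alpha$.

\emph{Restriction to the fixed locus.} Let $i:W^\alpha\to W$ be the inclusion, with conormal
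bundle $\cN$. By the definition of a chart, $w$ is not a zero divisor on $W^\alpha$. Hence $i$
restricts to a regular immersion of the zero loci of $w$, and induces $\Perf(BT)$-linear
functors $i_*:\sC^\alpha\to\sC$ and $i^*:\sC\to\sC^\alpha$. The composite $i_*i^*$ is tensoring
with $i_*\cO$. The composite $i^*i_*$ has a finite filtration with graded pieces
$-\otimes\Lambda^k\cN[k]$, coming from the Postnikov filtration on the derived
self-intersection. By additivity, these composites act on the homology of $\HH(-)_\alpha$ as
multiplication by the classes
\[[i_*\cO]\in K_0^{T\times\Gm}(W)\qquad\text{and}\qquad
\lambda_{-1}(\cN)\in K_0^{T\times\Gm}(W^\alpha).\]
The representation ring of $T\times\Gm$ acts on this homology through evaluation at
$(\alpha,1)$, because the standard character of $\Gm$ acts on both categories as $[2]$.
Thomason's localization theorem \cite{Tho92} says that, after localizing at $(\alpha,1)$,
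the map $i_*$ is an isomorphism on $K_0$ and $\lambda_{-1}(\cN)$ is a unit. Then $i^*$ is
a ring isomorphism which sends $[i_*\cO]$ to $\lambda_{-1}(\cN)$, so both classes are units.
It follows that $i^*:\HH(\sC)_\alpha\to\HH(\sC^\alpha)_\alpha$ is an equivalence.

\emph{Shifting to the identity.} The closure $D$ of $\langle\alpha\rangle$ acts trivially on
$W^\alpha$. So $\sC^\alpha$ is a direct sum indexed by the characters $\psi$ of $D$, and
tensoring with a character $\chi$ of $T$ multiplies the index by $\chi|_D$. Multiplying the
summand $\psi$ of $\HH(\sC^\alpha)$ by $\psi(\alpha)$ therefore gives an automorphism of mixed
complexes which is semilinear over translation by $\alpha$ on $T$. Hence
$\HH(\sC^\alpha)_\alpha\simeq\HH(\sC^\alpha)_1$.

\emph{Forgetting the torus.} Lemma \ref{lem:identity} and Corollary \ref{cor:basechange} give a
periodic equivalence $\HH(\sC^\alpha)_1\to\HH(\Sg(W^\alpha/\Gm))$. Finally, $Z(s)^\alpha$ is the
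zero locus of $s:Y^\alpha\to E^\alpha$. Theorem \ref{thm:koszul}, applied to this chart with the
trivial torus, identifies $\Sg(W^\alpha/\Gm)$ with $\DT(\widetilde U^\alpha)$.
\end{proof}

\section{The basic case}\label{sec:basic}

\subsection{Reduction to a torus}
Let $M=X/G$ be basic and quasi-smooth, with $G=\mathrm{GL}_n$ and $X^{\cl}$ quasi-affine.
Let $T\subset B\subset G$ be the diagonal torus and the upper triangular Borel subgroup.
Choose $Z(s)\to X$ as in Lemma \ref{lem:chart}, and consider
\[Z(s)/T\longrightarrow X/T\longrightarrow X/B\longrightarrow M.\]
The last map is the flag bundle of a vector bundle of rank $n$. The middle map is an
iterated affine bundle, as one sees by filtering the unipotent radical of $B$ by subgroups
normal in $B$ with successive quotients $\mathbb{G}_a$.

Given a conic open $U\subset\Sing(M)$, let $U_B\subset\Sing(X/B)$ and
$U_T\subset\Sing(Z(s)/T)$ be its preimages. Corollary \ref{cor:basechange} and
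Theorem \ref{thm:homotopy} show that
\begin{equation}\label{eq:reduction}
\DT(U)_{X/B}\simeq\DT(U_B)\longrightarrow\DT(U_T)
\end{equation}
is a periodic equivalence.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
If $U$ is an algebraic space, then
\[\fHP_\bullet(\DT(U))\simeq\RH\big(H^\bullet(U,\Phi_M),(-1)^\bullet\big)
\quad\text{and}\quad
\HP_i(\DT(U))\simeq\bigoplus_{j\equiv i\ (2)}H^j(U,\Phi_M).\]
\end{thm}

\begin{proof}
The map $U_T\to U$ is schematic, so $U_T$ is an algebraic space. Combining
\eqref{eq:flag}, \eqref{eq:reduction} and Theorem \ref{thm:kuranishi}, we obtain isomorphisms
of bundles with connection
\[\fHP_\bullet(\DT(U))^{\oplus n!}\simeq\fHP_\bullet(\DT(U_T))
\simeq\RH\big(H^\bullet(U_T,\phi_w\C),(-1)^\bullet\big).\]
By Lemma \ref{lem:sheaf}, $\phi_w\C$ is an even shift of the pullback of $\Phi_M$. The map
$U_T\to U_B$ is an iterated affine bundle, and $U_B\to U$ is a flag bundle. Homotopy invariance
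and the projective bundle formula in cohomology therefore give
\[H^\bullet(U_T,\phi_w\C)\simeq H^\bullet(U,\Phi_M)^{\oplus n!}\]
as $\Z/2$-graded vector spaces. These are finite-dimensional, so $\fHP_\bullet(\DT(U))$ has the
asserted rank in each parity. It is a direct summand of a regular singular connection with
monodromy $(-1)^\bullet$, so it is a connection of the same kind. This proves the first
assertion, and the second follows from Lemma \ref{lem:fold}.
\end{proof}

\begin{thm}\label{thm:fibers}
Let $U=\widetilde U/G$ be any conic open substack of $\Sing(M)$, let $A=\cO(G/\!\!/G)$, and let
$\alpha\in G$ be semisimple. Then
\[\HP(\DT(U))\otimes_A\C_\alpha\simeq\HP(\DT(\widetilde U^\alpha)).\]
Its $i$-th homology is $\bigoplus_{j\equiv i\ (2)}H^j(\widetilde U^\alpha,\Phi_{X^\alpha})$.
\end{thm}

\begin{proof}
We may assume that $\alpha\in T$. The Hochschild homologies of $\Perf(\mathrm{pt}/G)$ and
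$\Perf(\mathrm{pt}/B)$ are $A$ and $\cO(T)$, respectively. The characters
$t_1^{m_1}\cdots t_n^{m_n}$ with $0\le m_k\le n-k$ form a basis of $\cO(T)$ over $A$, and the
corresponding line bundles form a full relative exceptional collection for $X/B\to M$. Hence
$\HH(\DT(U))\otimes_A\cO(T)\simeq\HH(\DT(U_B))$, and so
\[\HH(\DT(U))\otimes_A\C_\alpha\simeq\HH(\DT(U_B))\otimes_{\cO(T)}\C_\alpha.\]
The module $\C_\alpha$ is perfect over both rings. Tensoring with it thus commutes with the Tate
construction and preserves negligible complexes. By \eqref{eq:reduction} and
Proposition \ref{prop:torusfibers},
\[\HP(\DT(U))\otimes_A\C_\alpha\simeq\HP(\DT(U')),\]
where $U'\subset\Sing(Z(s)^\alpha)$ is the preimage of $\widetilde U^\alpha$.

The fixed locus of a torsor under an equivariant vector bundle is a torsor under the
invariant part of that bundle. So $Z(s)^\alpha\to X^\alpha$ is an iterated affine bundle, and
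$\HP(\DT(U'))\simeq\HP(\DT(\widetilde U^\alpha))$ by Corollary \ref{cor:basechange} and
Theorem \ref{thm:homotopy}. The last assertion is Theorem \ref{thm:main} for the basic stack
$X^\alpha$.
\end{proof}

\subsection{Local surfaces}

\begin{cor}\label{cor:surfaces}
Let $\Sigma$ be a smooth projective surface. Let $U$ be one of the following moduli schemes on
$\mathrm{Tot}(\omega_\Sigma)$, in any numerical class: compactly supported stable sheaves,
Pandharipande--Thomas stable pairs, or ideal sheaves of compact subschemes of dimension at most
one. Regard $U$ as a conic open subset of $\Sing(M)$ as in \cite[\S\S1.2, 1.3]{Tod24}. Then the
conclusions of Theorem \ref{thm:intro} hold for $\DT(U)$. In particular,
\[\dim\HP_0(\DT(U))-\dim\HP_1(\DT(U))=(-1)^{\vdim M}\chi(U,\nu_U),\]
where the weighted Euler characteristic $\chi(U,\nu_U)$ of the Behrend function is the numerical
DT invariant.
\end{cor}

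\begin{proof}
We must check that $M$ is basic. Let $\mathfrak{M}$ be a quasi-compact open substack of the derived
stack of coherent sheaves on $\Sigma$ with a fixed Hilbert polynomial $h$, and let $F$ be the
universal sheaf. For $m\gg0$, the complex $\mathcal{E}_m=R\Gamma(\Sigma,F(m))$ is a vector bundle of
rank $n=h(m)$ on $\mathfrak{M}$. Its frame bundle $X$ is a derived scheme whose truncation is open in
a Quot scheme. For $l\gg m$, the line bundle
\[(\det\mathcal{E}_l)^{\otimes n}\otimes(\det\mathcal{E}_m)^{\otimes-h(l)}\]
is ample on $X^{\cl}$, and scalar automorphisms act trivially on it. Thus both
$\mathfrak{M}=X/\mathrm{GL}_n$ and its rigidification $X/\mathrm{PGL}_n$ are basic.

For stable sheaves, $M$ is such a rigidification. In the other two cases, $M$ is a quasi-compact
open substack of the stack of pairs $(F,\cO_\Sigma\to F)$. The stack of pairs is affine over the stack
of sheaves, so $M$ is quasi-affine over some $\mathfrak{M}$ and is again basic. The formula for the
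Euler characteristic follows because the pointwise Euler characteristic of $\varphi_M|_U$ is $\nu_U$
\cite{BBDJS15}.
\end{proof}

\end{document}
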